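\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}

\def\B{\mathcal{B}}
\def\D{\mathcal{D}}
\def\O{\mathcal{O}}
\def\F{\mathbb{F}}
\def\Z{\mathbb{Z}}
\def\Ga{\Gamma}
\def\ga{\gamma}
\def\La{\Lambda}
\def\ep{\varepsilon}
\def\GL{\operatorname{GL}}
\def\SL{\operatorname{SL}}
\def\PGL{\operatorname{PGL}}
\def\Aut{\operatorname{Aut}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Zeta functions of arithmetic and exotic Ramanujan complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the zeta and $L$-functions of a finite complex of type $\tilde A_2$ do not detect whether the complex is arithmetic. For each square prime power $q\ge 9$, among other values of $q$, we construct infinitely many Ramanujan complexes of order $q$ which are covered by exotic buildings and have nonlinear fundamental groups. Each is isospectral, for the whole Iwahori-Hecke algebra, to a congruence quotient of the Bruhat-Tits building of $\PGL_3$. When $q$ is a power of $9$, there are congruence quotients with an arbitrarily large number $N$ of vertices which are isospectral to at least $\exp(cN^{1/12})$ such complexes with pairwise nonisomorphic fundamental groups.
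\end{abstract}

\maketitle

\section{Introduction}

A finite quotient $X$ of an affine building carries two kinds of information. Its spectral information consists of the eigenvalues of the Hecke operators, or equivalently of the numbers of closed walks and galleries of each type. Its group theoretic information is the fundamental group, a lattice in the automorphism group of the building. One would like to know how much of the second is determined by the first.

The spectral information is recorded by zeta functions. For graphs these go back to Ihara \cite{Ih}. For quotients of the building of $\PGL_3$ there are an $L$-function, a zeta function of geodesic walks and a zeta function of geodesic galleries, which satisfy an identity found in \cite{KL,KLW}. This identity was recently extended to $\PGL_n$ in \cite{KY}, and to complexes of type $\tilde A_2$ with no ambient algebraic group in \cite{KW}. The complexes whose $L$-function satisfies the Riemann hypothesis are the Ramanujan complexes. Infinite families of them were obtained from congruence subgroups in \cite{Li,LSV1,LSV2,Sa}.

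For compact locally symmetric spaces of an absolutely simple group, the spectrum determines whether the fundamental group is arithmetic. This is due to Reid \cite{Re} for hyperbolic surfaces and to Prasad and Rapinchuk \cite{PR} in general. The spectrum need not determine the commensurability class, as Lubotzky, Samuels and Vishne \cite{LSV3} showed, but the lattices in their examples are all arithmetic and lie in the same group. Families of mutually isospectral locally symmetric spaces of size roughly $V^{c\log V}$, where $V$ is the volume, were constructed in \cite{BGG,Mc}. In type $\tilde A_2$ the question of arithmeticity takes a sharper form, since there exist exotic buildings, which come from no algebraic group. Lattices in them appear in \cite{CMSZ}, and Lou\'e \cite{Lo} constructed vertex-transitive ones of arbitrarily large order. By Bader, Caprace and L\'ecureux \cite{BCL}, they have no infinite linear quotients.

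In this paper we prove that the spectrum does not detect arithmeticity in type $\tilde A_2$, even for Ramanujan complexes of a fixed order and unbounded size. Let $q=r^e\ne4$, where $r$ is a prime power and $e\ge2$ is prime to $3$. We show that infinitely many congruence quotients of the Bruhat-Tits building of order $q$ are isospectral to quotients of exotic buildings (Theorem \ref{main1}). To our knowledge, these are the first infinite families of nonarithmetic two-dimensional Ramanujan complexes of bounded degree. When $r$ is a power of $3$, we find $\exp(cN^{1/12})$ mutually isospectral Ramanujan complexes on $N$ vertices, whose fundamental groups are pairwise nonisomorphic and fall into at least $cN^{1/12}$ quasi-isometry classes (Theorem \ref{main2}). As is usual for zeta functions of graphs, multiple edges are allowed, and our examples have them.

The sections are arranged as follows. Definitions and two known theorems are collected in \S2. In \S3 we show that the spectrum depends only on the pairs of edges which lie in a common chamber. In \S4 we describe a switching which preserves these pairs and makes the universal cover exotic. The exchange of triples on which it rests is the one applied by Lou\'e \cite{Lo} to triangle presentations; here it is performed at three vertices of a large complex, in the spirit of the switching of graphs \cite{GM}. Congruence quotients admitting such a switching are constructed in \S5. In \S6 we produce many independent switchings in characteristic $3$ and count the resulting complexes.

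\section{Preliminary}

\subsection{Complexes of type $\tilde A_2$}
An \emph{$\tilde A_2$-complex of order $q$} is a connected two-dimensional cell complex $X$ with the following properties:
\begin{enumerate}
\item each vertex has a type in $\Z/3\Z$, and each $2$-cell, called a chamber, is a triangle with one vertex of each type;
\item the link of each vertex is the incidence graph of a projective plane of order $q$.
\end{enumerate}
Two vertices may be joined by several edges. Every edge lies in $q+1$ chambers. We direct each edge from type $i$ to type $i+1$, so that a chamber is a closed directed path of length three. A pair of distinct edges of a chamber is called a \emph{corner}. The corners at a vertex are the edges of its link. In particular, a corner lies in exactly one chamber.

The universal cover of $X$ is a building of type $\tilde A_2$ \cite{Ti}. It is called \emph{Bruhat-Tits} if it is the building of $\PGL_3(\Delta)$ for a finite-dimensional division algebra $\Delta$ over a nonarchimedean local field, and \emph{exotic} otherwise. We use the same words for $X$. The following two results will be needed.

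\begin{theorem}[\cite{BCL}]\label{nonlinear}
If $X$ is finite and exotic, then every homomorphism from $\pi_1(X)$ to $\GL_n(R)$, for any $n$ and any commutative unital ring $R$, has finite image.
\end{theorem}

\begin{theorem}[\cite{KrW}]\label{rigid}
A quasi-isometry between two thick locally finite buildings of type $\tilde A_2$ is at bounded distance from a unique isomorphism.
\end{theorem}

By the uniqueness, an equivariant quasi-isometry gives an equivariant isomorphism. Thus two finite $\tilde A_2$-complexes with isomorphic fundamental groups are isomorphic.

\subsection{Zeta and $L$-functions}
Suppose that $X$ is finite. Let $A_1$ be the adjacency matrix of its directed $1$-skeleton and let $A_2=A_1^t$. Let $L_E$ be the matrix indexed by edges whose $(\ep,\ep')$ entry is $1$ if $\ep'$ starts where $\ep$ ends and $\{\ep,\ep'\}$ is not a corner, and is $0$ otherwise. For $i\in\Z/3\Z$, define an operator on the space $\mathcal H(X)$ of complex functions on chambers by
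$$T_ih(c)=\sum_{c'}h(c'),$$
where $c'$ runs through the $q$ other chambers on the edge of $c$ opposite to its vertex of type $i$. These operators make $\mathcal H(X)$ a module over the Iwahori-Hecke algebra of type $\tilde A_2$. The $L$-function and the zeta functions of geodesic walks and galleries are
\begin{gather*}
L(X,u)=\det(I-A_1u+qA_2u^2-q^3u^3I)^{-1},\\
Z_1(X,u)=\det(I-L_Eu)^{-1},\qquad Z_2(X,u)=\det(I-T_0T_1T_2u^3)^{-1}.
\end{gather*}

The functions depending only on the type of a vertex contribute the factor $(1-u^3)(1-q^3u^3)(1-q^6u^3)$ to $L(X,u)^{-1}$. The complex $X$ is \emph{Ramanujan} if all remaining zeros have absolute value $q^{-1}$. This says that the nontrivial spectrum of $A_1$ lies in its $L^2$-spectrum on the universal cover, which is the same for all buildings of type $\tilde A_2$ and order $q$ \cite{Ca}.

We call $X$ and $X'$ \emph{isospectral} if there is a unitary map $\mathcal H(X)\to\mathcal H(X')$ commuting with $T_0$, $T_1$ and $T_2$.

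\section{Zeta functions of complexes with the same corners}

Let $X$ and $X'$ be finite $\tilde A_2$-complexes of order $q$ with the same typed $1$-skeleton and the same corners. Then they have the same matrices $A_1$, $A_2$ and $L_E$. They also have the same number of chambers, namely one third of the number of corners. The chambers themselves may differ, and we now compare the two Hecke modules.

For an edge $\ep$, let $\mathbf 1_\ep\in\mathcal H(X)$ be the characteristic function of the set of chambers containing $\ep$, and define $\mathbf 1'_\ep\in\mathcal H(X')$ in the same way. We have
$$\langle\mathbf 1_\ep,\mathbf 1_{\ep'}\rangle=
\begin{cases}q+1&\text{if }\ep=\ep',\\ 1&\text{if $\{\ep,\ep'\}$ is a corner,}\\0&\text{otherwise.}\end{cases}$$
The same formula holds in $X'$. Hence $\mathbf 1_\ep\mapsto\mathbf 1'_\ep$ defines a linear isometry between the spans of the two families. The orthogonal complements, which are the Steinberg parts as in \cite{KLW}, have the same dimension. So this isometry extends to a unitary map $U:\mathcal H(X)\to\mathcal H(X')$.

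The operator $(I+T_i)/(q+1)$ is the orthogonal projection onto the span of those $\mathbf 1_\ep$ for which $\ep$ has no vertex of type $i$. Since $U$ carries this span onto its counterpart in $\mathcal H(X')$, it commutes with $T_i$. We have proved

\begin{theorem}\label{corners}
Two finite $\tilde A_2$-complexes with the same typed $1$-skeleton and the same corners are isospectral. They have the same functions $L$, $Z_1$ and $Z_2$, and one is Ramanujan if and only if the other is.
\end{theorem}

The Hodge Laplacians have the same spectra as well. In degrees $0$ and $1$ they are the same matrices, and in degree $2$ the Laplacian is $3I+T_0+T_1+T_2$.

\section{Switching on finite quotients of the building of $\PGL_3$}

\subsection{The Cartwright-Steger lattice}
Let $\D$ be the cyclic algebra over $\F_q(t)$ given by
$$\D=\F_{q^3}(t)\oplus\F_{q^3}(t)z\oplus\F_{q^3}(t)z^2,\qquad z^3=t,\qquad za=a^qz\quad(a\in\F_{q^3}).$$
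It is a division algebra, ramified exactly at $t=0$ and $t=\infty$. It splits over $K=\F_q((t-1))$. Denote by $\B$ the building of $\PGL_3(K)$. Put
$$C=\{a\in\F_{q^3}:a^{1+q+q^2}=1\},\qquad g_a=1-az\quad(a\in C).$$
Each $g_a$ has reduced norm $1-t$. Cartwright and Steger \cite{CS} proved that the subgroup $\tilde\Ga$ of $\PGL_3(K)$ generated by the $g_a$ acts simply transitively on the vertices of $\B$. Moreover each $g_a$ raises types by one, and there is a vertex $o$ of type $0$ whose neighbors of type $1$ are the $q^2+q+1$ vertices $g_ao$. See also \cite{LSV2}, where $z^{-1}$ is used in place of $z$.

To describe the chambers, let $\psi(x)=-1-1/x$, a fractional linear transformation of order three, and set
$$D=\{d\in\overline{\F}_q:1+d+d^{1+q}=0\}=\{d:d^q=\psi(d)\}.$$
The defining polynomial is separable, so $|D|=q+1$. As $\psi^3=1$ and $x\,\psi(x)\,\psi^2(x)=1$, we have $D\subset C$. The map $d\mapsto d^q$ permutes $D$. Its fixed points satisfy $d^2+d+1=0$, and its other orbits have three elements. Expanding the product gives
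\begin{equation}\label{relation}
g_a\,g_{ad}\,g_{ad^{1+q}}=1-a(1+d+d^{1+q})z+a^{1+q}(1+d+d^{1+q})^qz^2-t=1-t
\end{equation}
for $a\in C$ and $d\in D$. This exhibits $q+1$ chambers on the edge from $o$ to $g_ao$, hence all of them. Since $\B$ is simply connected, the relations $g_ag_{ad}g_{ad^{1+q}}=1$ present $\tilde\Ga$.

Let $\Ga$ be the type-preserving subgroup of $\tilde\Ga$. It has index three and acts freely on $\B$. For a subgroup $\Ga'$ of finite index in $\Ga$, the quotient $X=\Ga'\backslash\B$ is a finite $\tilde A_2$-complex with the following description.
\begin{itemize}
\item The vertex set is $\Ga'\backslash\tilde\Ga$.
\item For each vertex $x$ and each $a\in C$ there is an edge with label $a$ from $x$ to $xg_a$.
\item The chambers are the directed paths with labels $(a,ad,ad^{1+q})$, where $a\in C$ and $d\in D$. This set of triples is invariant under cyclic rotation.
\end{itemize}
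In particular, an edge with label $a$ followed by an edge with label $b$ is a corner if and only if $b/a\in D$. We call $b/a$ the \emph{ratio} of the corner. The successive ratios around a chamber are $d,d^q,d^{q^2}$.

\subsection{Switching}
Fix a subgroup $C_0$ of $C$ and a three-element orbit $E\subset D\cap C_0$ of the map $d\mapsto d^q$. Let $\tilde\La$ be the subgroup of $\tilde\Ga$ generated by the $g_a$ with $a\in C_0$, and let $\La=\tilde\La\cap\Ga$.

A \emph{site} of $X=\Ga'\backslash\B$ is an orbit of $\tilde\La$ on $\Ga'\backslash\tilde\Ga$ with exactly three elements. It consists of vertices $x_i$ of type $i$, for $i\in\Z/3\Z$, such that $x_ig_a=x_{i+1}$ for all $a\in C_0$. Distinct sites are disjoint. For $\ga\in\Ga$,
\begin{equation}\label{site}
\Ga'\ga\text{ lies in a site}\iff\ga\La\ga^{-1}\subset\Ga'.
\end{equation}

Every directed path of length three from $x_0$ with labels in $C_0$ is closed. To \emph{switch} at the site, we remove the chambers starting at $x_0$ with labels
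$$(a,\ ad,\ ad^{1+q}),\qquad a\in C_0,\ d\in E,$$
and attach triangles along the closed paths starting at $x_0$ with labels
$$(a,\ ad,\ ad^{1+q^2}),\qquad a\in C_0,\ d\in E.$$
The successive ratios around a new triangle are $d,d^{q^2},d^q$. Therefore, at each $x_i$, the new triangles contain each pair of consecutive labels $(b,bd')$ with $b\in C_0$ and $d'\in E$ exactly once, and contain no other pair. The same is true of the removed chambers. So switching changes neither the corners nor the links.

For a set $S$ of sites, denote by $X_S$ the result of switching at all sites in $S$. Theorem \ref{corners} gives

\begin{proposition}\label{switch}
$X_S$ is an $\tilde A_2$-complex of order $q$. It is isospectral to $X$ and has the same functions $L$, $Z_1$ and $Z_2$.
\end{proposition}

\subsection{The universal cover of $X_S$}
Let $\ep$ be an edge of an $\tilde A_2$-complex whose links are Desarguesian. Denote by $P^-_\ep$ and $P^+_\ep$ the sets of corners containing $\ep$ at its initial and terminal vertex. Each of them is a range of points or a pencil of lines in a link. Hence it carries a group of projectivities $\Pi^\pm_\ep$, which is $\PGL_2(\F_q)$ in its action on the projective line. The chambers on $\ep$ define a bijection
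$$m_\ep:P^-_\ep\to P^+_\ep.$$
These bijections together determine all chambers. Call $\ep$ \emph{regular} if $m_\ep\Pi^-_\ep m_\ep^{-1}=\Pi^+_\ep$. Regularity is preserved by isomorphisms, whether or not they preserve types, and an edge is regular if and only if its lifts to the universal cover are.

\begin{proposition}\label{regular}
Every edge of a Bruhat-Tits building of type $\tilde A_2$ is regular.
\end{proposition}

\begin{proof}
Let $\varpi$ be a uniformizer of $\Delta$. The two vertices of an edge can be represented by lattices $M\supset M'\supset M\varpi$ such that $W=M'/M\varpi$ has dimension two over the residue field. The chambers on the edge correspond to the lines in $W$. One link is the projective plane of $M/M\varpi$, of which $W$ is a subspace. The other is that of $M'/M'\varpi$, of which $W$ is a quotient. In both cases the group of projectivities is $\PGL(W)$.
\end{proof}

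\begin{proposition}\label{normalizer}
Let $\beta$ be a permutation of $\mathbb P^1(\F_q)$ which normalizes $\PGL_2(\F_q)$.
\begin{enumerate}
\item If $q\ge5$, then $\beta$ is not a $3$-cycle.
\item If $q\ge9$ and $\beta$ is a product of two $3$-cycles, then $\beta=1$.
\end{enumerate}
\end{proposition}

\begin{proof}
A permutation of either kind fixes at least three points, which we may take to be $0$, $1$ and $\infty$. Then $\beta$ normalizes the stabilizer of $\infty$. The nontrivial translations are the elements of this stabilizer with no other fixed point, so $\beta$ normalizes the group of translations and is additive. It also normalizes the stabilizer of $0$ and $\infty$, so it is multiplicative. Thus $\beta$ is an automorphism of $\F_q$.

If $\beta\ne1$, it moves exactly $q-q_0$ points, where $q_0$ is the order of a proper subfield. For $q\ge5$ this number is at least $6$, with equality only for $q=8$ and $q=9$. This proves (1), and (2) for $q>9$. For $q=9$ the nontrivial automorphism is a product of three transpositions. It is odd, whereas a product of two $3$-cycles is even.
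\end{proof}

Identify the sets $P^\pm_\ep$ in $X$ with $D$ by means of ratios. Then $m_\ep(d)=d^q$, and $\ep$ is regular by Proposition \ref{regular}. In $X_S$ the groups $\Pi^\pm_\ep$ are the same as in $X$. The bijection $m_\ep$ changes only if $\ep$ starts in a site of $S$ and has label in $C_0$. In that case it becomes
\begin{equation}\label{matching}
m^S_\ep(d)=\begin{cases}d^{q^2}&\text{if }d\in E,\\ d^q&\text{if }d\notin E,\end{cases}
\end{equation}
which differs from $m_\ep$ by a $3$-cycle. Two bijections carrying $\Pi^-_\ep$ to $\Pi^+_\ep$ differ by a permutation normalizing $\Pi^-_\ep$. So Propositions \ref{regular} and \ref{normalizer}(1) yield

\begin{theorem}\label{exotic}
Let $q\ge5$. The irregular edges of $X_S$ are the edges which start in a site of $S$ and have label in $C_0$. In particular, $X_S$ is exotic whenever $S$ is nonempty.
\end{theorem}

For example, take $C_0=C$ and $\Ga'=\Ga$. Then the three vertices of $X$ form a site. Hence for every prime power $q\ge5$ there is a Bruhat-Tits complex of order $q$ which is isospectral to an exotic one. To obtain large complexes of a fixed order, we need $\La$ to lie in congruence subgroups of large index.

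\section{Exotic Ramanujan complexes}

From now on, assume that
\begin{equation}\label{q}
q=r^e\ne4,\qquad r\text{ a prime power},\qquad e\ge2,\qquad 3\nmid e.
\end{equation}
In particular $q\ge9$. We take $C_0=C\cap\F_{r^3}$.

To choose $E$, let $\eta=\pm1$ be congruent to $e$ modulo $3$. The equation $x^r=\psi^\eta(x)$ reads $x^{r+1}+x+1=0$ or $x^{r+1}+x^r+1=0$, so it has $r+1\ge3$ distinct solutions. They satisfy $x^{r^3}=x$ and $x^q=\psi^{\eta e}(x)=\psi(x)$, and therefore lie in $D\cap C_0$. At most two of them are fixed by $x\mapsto x^q$. Let $E$ be the orbit of one which is not.

\subsection{Congruence subgroups containing $\La$}
An element of $\Ga$ is a word in the $g_a^{\pm1}$ whose exponent sum is a multiple $3m$ of three. Dividing this word by $(1-t)^m$ gives an element of $\D$ of reduced norm one. By \eqref{relation} and the presentation of $\tilde\Ga$, this element does not depend on the word. In this way we regard $\Ga$ as a subgroup of $\SL_1(\D)$.

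Choose a monic irreducible polynomial $f\in\F_r[t]$, different from $t$ and $t-1$, of degree prime to $e$. It remains irreducible over $\F_q$. Let $\O_0\subset\O$ be the $f$-adic completions of $\F_r[t]$ and $\F_q[t]$, and put
$$Q=(q/r)^{\deg f}.$$
As $3\nmid e$, the map $a\mapsto a^q$ generates the Galois group of $\F_{r^3}/\F_r$, and $\F_{r^3}\otimes_{\F_r}\F_q=\F_{q^3}$. Since $t$ is a unit in $\O_0$, the $f$-adic completion of the cyclic order $\bigoplus_{i=0}^2\F_{r^3}[t]z^i$ is isomorphic to $M_3(\O_0)$. Extending scalars identifies the completion of $\bigoplus_{i=0}^2\F_{q^3}[t]z^i$ with $M_3(\O)$. As $1-t$ is also a unit, we obtain
$$\Ga\subset\SL_3(\O),\qquad\La\subset\SL_3(\O_0).$$

The closure of $\Ga$ in $\SL_3(\O)$ is open. Indeed, let $\Ga^1$ be the group of elements of $\SL_1(\D)$ which are integral at every place other than $t=1$. Here integrality refers to the above order at the split places and is automatic at $0$ and $\infty$. The group $\Ga^1$ is discrete in $\SL_3(K)$ and contains the cocompact lattice $\Ga$, so $[\Ga^1:\Ga]$ is finite. By strong approximation \cite{Pr}, $\Ga^1$ is dense in $\SL_3(\O)$. Hence there is an integer $j_0$ such that
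\begin{equation}\label{open}
\text{the closure of $\Ga$ contains all $g\in\SL_3(\O)$ with $g\equiv I\bmod f^{j_0}$.}
\end{equation}

Let $\mu$ be the group of cube roots of unity in $\O$; it is trivial in characteristic $3$. For $j\ge1$ define
$$\Ga_j=\{\ga\in\Ga:\ \ga\bmod f^j\in\mu\cdot\SL_3(\O_0/f^j)\},\qquad X^{(j)}=\Ga_j\backslash\B.$$
By \eqref{open}, the number $N_j=3[\Ga:\Ga_j]$ of vertices of $X^{(j)}$ satisfies
\begin{equation}\label{size}
N_j\asymp\frac{|\SL_3(\O/f^j)|}{|\SL_3(\O_0/f^j)|}\asymp Q^{8j},
\end{equation}
with constants independent of $j$.

\begin{proposition}\label{ramanujan}
The complex $X^{(j)}$ is Ramanujan.
\end{proposition}

\begin{proof}
Let $\tilde\Ga(f^n)$ be the kernel of $\tilde\Ga\to\PGL_3(\O/f^n)$. Lubotzky, Samuels and Vishne \cite{LSV1,LSV2} proved that the nontrivial spectrum of $A_1$ on $\tilde\Ga(f^n)\backslash\B$ lies in its spectrum on $\B$. Their proof uses the theorem of Lafforgue \cite{La} and the Jacquet-Langlands correspondence, established in positive characteristic in \cite{BR}. Passing to the subgroup $\Ga\cap\tilde\Ga(f^n)$, of index $1$ or $3$, only multiplies eigenvalues by cube roots of unity. So the quotient by this subgroup is Ramanujan, and so is every $\tilde A_2$-complex which it covers.

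It remains to check that $\Ga\cap\tilde\Ga(f^{3j})\subset\Ga_j$. An element of the former group is congruent modulo $f^{3j}$ to a scalar $u$ with $u^3\equiv1\bmod f^{3j}$. Then $u$ is congruent modulo $f^j$ to an element of $\mu$. This follows from $u^3-1=(u-1)^3$ in characteristic $3$, and from Hensel's lemma otherwise.
\end{proof}

\subsection{Comparing the arithmetic and the exotic quotients}
Since $\La\subset\Ga_j$, the complex $X^{(j)}$ has a site by \eqref{site}. Let $Y^{(j)}$ be the result of switching there. Combining \eqref{size}, Propositions \ref{switch} and \ref{ramanujan}, and Theorems \ref{nonlinear} and \ref{exotic}, we arrive at the first main result.

\begin{theorem}\label{main1}
Suppose that $q$ satisfies \eqref{q}. There are finite $\tilde A_2$-complexes $X^{(j)}$ and $Y^{(j)}$ of order $q$, whose numbers of vertices tend to infinity with $j$, such that
\begin{enumerate}
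\item $X^{(j)}$ and $Y^{(j)}$ are isospectral and have the same functions $L$, $Z_1$ and $Z_2$;
\item both are Ramanujan;
\item $X^{(j)}$ is the quotient of the Bruhat-Tits building of $\PGL_3(K)$ by a congruence lattice;
\item $Y^{(j)}$ is exotic, and every finite-dimensional linear representation of its fundamental group, over any field, has finite image.
\end{enumerate}
\end{theorem}

\section{Large isospectral families}

In this section assume in addition that $r$ is a power of $3$. We take $j=3i$ with $i\ge j_0$, and write $X=X^{(j)}$ and $N=N_j$. The letters $c,c_1,c_2,\dots$ denote positive constants independent of $i$.

\subsection{The number of sites}
In characteristic $3$ the group $\SL_3(\O/f^j)$ has a large center, and its elements give rise to sites.

\begin{proposition}\label{many}
The number $k$ of sites of $X$ satisfies $k\ge Q^{2i}\ge c_1N^{1/12}$.
\end{proposition}

\begin{proof}
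Let $H$ and $H_0$ be the images of $1+f^i\O$ and $1+f^i\O_0$ in $(\O/f^{3i})^\times$. Every $u\in H$ satisfies $u^3=1$, so $uI\in\SL_3(\O/f^{3i})$. This matrix lifts to $\SL_3(\O)$ and is congruent to $I$ modulo $f^{j_0}$. By \eqref{open}, there is $\ga_u\in\Ga$ with $\ga_u\equiv uI\bmod f^{3i}$.

Conjugation by $\ga_u$ is trivial modulo $f^{3i}$, whence $\ga_u\La\ga_u^{-1}\subset\Ga_j$. By \eqref{site}, the vertex $\Ga_j\ga_u$, which has type $0$, lies in a site. Two such vertices $\Ga_j\ga_u$ and $\Ga_j\ga_{u'}$ coincide only if $u/u'\in H_0$. A site contains just one vertex of type $0$, so $k\ge[H:H_0]=Q^{2i}$. Finally $N\asymp Q^{24i}$ by \eqref{size}.
\end{proof}

\subsection{Isomorphisms between the complexes $X_S$}
There are $2^k$ choices of $S$. To see that few of the resulting complexes coincide, we first show that $X$ can be recovered from $X_S$.

\begin{proposition}\label{undo}
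Let $h:X_S\to X_{S'}$ be an isomorphism. Its restriction to the $1$-skeleton extends to an automorphism of $X$, and it maps the union of the sites in $S$ onto the union of the sites in $S'$.
\end{proposition}

\begin{proof}
The second assertion follows from Theorem \ref{exotic}, since $h$ preserves irregular edges.

As $X$, $X_S$ and $X_{S'}$ have the same corners, $h$ permutes the links of $X$ and their groups of projectivities. Let $\ep$ be an edge. Transport the bijection $m_\ep$ of $X$ by $h$, inverting it if $h$ reverses the direction of $\ep$, and call the result $h_*m_\ep$. Both $h_*m_\ep$ and $m_{h\ep}$ carry $\Pi^-_{h\ep}$ to $\Pi^+_{h\ep}$. We also have $h_*m^S_\ep=m^{S'}_{h\ep}$.

If $\ep$ is regular in $X_S$, then $h\ep$ is regular in $X_{S'}$, and the last equality says that $h_*m_\ep=m_{h\ep}$. Otherwise \eqref{matching} shows that $m_{h\ep}^{-1}\circ h_*m_\ep$ is a product of two $3$-cycles. It normalizes $\Pi^-_{h\ep}$, so it is trivial by Proposition \ref{normalizer}(2). Thus $h$ preserves all the bijections $m_\ep$, and hence the chambers of $X$.
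\end{proof}

\begin{proposition}\label{aut}
The automorphisms of $X$ induce at most $N^{c_2}$ permutations of its vertices.
\end{proposition}

\begin{proof}
The $1$-skeleton of $X$ is regular of degree $2(q^2+q+1)$, and by Proposition \ref{ramanujan} its second largest eigenvalue is at most $6q$. Hence its diameter $R$ is $O(\log N)$. The permutation induced by an automorphism is determined by the restriction of a lift $\tilde h\in\Aut(\B)$ to the vertices within distance $R$ of $o$. We may choose the lift so that $\tilde h(o)$ belongs to a fixed set of $N$ representatives.

Every automorphism of $\B$ is induced by a collineation or a correlation of the projective plane over $K$ at infinity \cite{We}. So the stabilizer of $o$ contains $\PGL_3(\mathfrak o)\rtimes\Aut(\mathfrak o)$ with index two, where $\mathfrak o=\F_q[[\varpi]]$ and $\varpi=t-1$. The vertices within distance $R$ of $o$ are represented by lattices between $\varpi^R\mathfrak o^3$ and $\mathfrak o^3$. This subgroup therefore acts on them through $\PGL_3(\mathfrak o/\varpi^R)\rtimes\Aut(\mathfrak o/\varpi^R)$, which has order at most $q^{10R}$. Altogether there are at most $2Nq^{10R}$ restrictions.
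\end{proof}

\subsection{Counting}
We can now prove the second main result.

\begin{theorem}\label{main2}
Suppose that $q$ is a power of $3$ satisfying \eqref{q}, for instance $q=9$. There is a constant $c>0$ with the following property. For infinitely many $N$ there is a family of at least $\exp(cN^{1/12})$ Ramanujan $\tilde A_2$-complexes of order $q$ on $N$ vertices such that
\begin{enumerate}
\item all members are isospectral and have the same functions $L$, $Z_1$ and $Z_2$;
\item one member is a congruence quotient of $\B$, and all the others are exotic and have nonlinear fundamental groups;
\item the fundamental groups are pairwise nonisomorphic;
\item the fundamental groups lie in at least $cN^{1/12}$ distinct quasi-isometry classes.
\end{enumerate}
\end{theorem}

\begin{proof}
Take one representative of each isomorphism class among the complexes $X_S$. By Propositions \ref{undo} and \ref{aut}, each class arises from at most $N^{c_2}$ sets $S$. By Proposition \ref{many}, the number of classes is therefore at least
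$$2^kN^{-c_2}\ge\exp(cN^{1/12})$$
once $i$ is large. Propositions \ref{switch} and \ref{ramanujan} give (1) and the Ramanujan property. Theorems \ref{exotic} and \ref{nonlinear} give (2), and (3) follows from Theorem \ref{rigid}.

For (4), run the simple random walk on the $1$-skeleton of the universal cover of $X_S$, from any starting vertex. Let $p_n$ be the probability that after $n$ steps it is at an endpoint of an irregular edge. The walk projects to the simple random walk on the $1$-skeleton of $X_S$, which is finite, connected, regular and not bipartite. By Theorem \ref{exotic},
$$\lim_{n\to\infty}p_n=3|S|/N.$$
So the universal cover determines $|S|$. By Theorem \ref{rigid}, the $k+1$ possible values of $|S|$ give distinct quasi-isometry classes of fundamental groups.
\end{proof}

By \eqref{size}, consecutive values of $N$ in Theorem \ref{main2} have bounded ratio. Hence, after decreasing $c$, the number of Ramanujan $\tilde A_2$-complexes of order $9$ with at most $N$ vertices is at least $\exp(cN^{1/12})$ for all large $N$.

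The method has limits. It uses a proper subfield of $\F_q$, so for prime $q\ge5$ it gives only the complexes with three vertices in \S4. It cannot give simplicial examples, because a simplicial complex is determined by its corners. We also do not know whether the groups $\pi_1(X_S)$ with $S$ nonempty are residually finite.

\end{document}
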